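\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[textwidth=16.1cm,centering]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\CC}{\mathscr{C}(\Omega,v)}
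\newcommand{\PP}{\mathscr{P}(\Omega,v)}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Le}{\lvert\log\eps\rvert}
\newcommand{\mres}{\mathbin{\llcorner}}
\newcommand{\oO}{\overline{\Omega}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1} (#2).}

\title{$\Gamma$-convergence for Ginzburg-Landau type functionals\\
with an arbitrary vacuum manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the $\Gamma$-limit, at the logarithmic scale and in every dimension, of Ginzburg-Landau type functionals with $k$-growth whose potential vanishes on a closed, connected manifold~$\NN$. The fundamental group of~$\NN$ may be infinite and non-Abelian, and the potential need only be continuous. The limit is a weighted area, defined on a non-commutative substitute for flat chains. The energy of minimisers concentrates on a rectifiable solution of a homotopical Plateau problem in codimension~$k$. For $k=2$, the result covers all manifolds and all $\NN$-valued data in the trace space. For $k\geq3$, it covers all manifolds if the datum has mild singularities, and we identify exactly the manifolds for which it covers all data.
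\end{abstract}

\section{Introduction}

Fix integers $n\geq0$ and $k\geq2$, set $d:=n+k$, and let $\Omega\subseteq\R^d$ be a bounded domain with smooth boundary. We study, as $\eps\to0$, the energy
\begin{equation}\label{energy}
 E_\eps(u):=\int_\Omega e_\eps(u),\qquad
 e_\eps(u):=\frac1k|\nabla u|^k+\frac1{\eps^k}f(u),
\end{equation}
on the space $W^{1,k}_v(\Omega,\R^m)$ of Sobolev maps with trace~$v$. The potential $f\geq0$ vanishes on a manifold~$\NN$, in which $v$ takes its values. Topological obstructions may force minimisers to develop $n$-dimensional defects, whose cost is of order~$\Le$.

For $\NN=\Sph^{k-1}$, the $\Gamma$-limit of $E_\eps/\Le$ is a multiple of the mass of integral currents \cite{JS,ABO}. Canevari and Orlandi~\cite{CO} extended this result to $(k-2)$-connected manifolds with Abelian fundamental group, and to $C^1$ potentials with $f\geq\lambda_0\dist^2(\cdot,\NN)$. Their limit is the mass of flat chains with coefficients in $\pi_{k-1}(\NN)$; see~\cite{CLOO} for the $p$-Dirichlet energy under the same topological assumptions. They left open the non-Abelian case, which includes biaxial nematics and in which flat chains are not available.

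As far as we know, the results on this question all concern $k=2$. Planar domains were treated, for any~$\NN$, by Monteil, Rodiac and Van Schaftingen~\cite{MRV}. In higher dimension, the known results are about minimisers and require $\pi_1(\NN)$ to be finite. Under this assumption, Canevari, Fu and Wang~\cite{CFW1} showed that the energy of local minimisers concentrates on a stationary varifold with quantised density. In~\cite{CFW2} they proved that the limit of global minimisers solves a homotopical Plateau problem, when $\Omega\subseteq\R^3$ is strongly convex and the datum has finitely many singularities. The analogous result for $p$-harmonic maps had been obtained by Bulanyi, Van Schaftingen and Van Vaerenbergh~\cite{BVV}.

Here we prove compactness and $\Gamma$-convergence in every dimension and codimension, under the following assumptions.
\begin{enumerate}[label=(H\textsubscript{\arabic*})]
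\item\label{H1} The function $f\colon\R^m\to[0,+\infty)$ is continuous, and $\NN:=f^{-1}(0)$ is a smooth, compact, connected manifold without boundary.
\item\label{H2} The datum $v$ belongs to $W^{1-1/k,k}(\partial\Omega,\NN)$. If $k\geq3$ and $n\geq1$, we also assume \emph{one} of these conditions:
\begin{enumerate}[label=(\alph*)]
\item the groups $\pi_1(\NN),\ldots,\pi_{k-2}(\NN)$ are finite;
\item there is a finite union $\Gamma\subseteq\partial\Omega$ of Lipschitz images of $[0,1]^{n-1}$ such that $v$ is locally Lipschitz outside~$\Gamma$ and $|\nabla v|\leq C/\dist(\cdot,\Gamma)$.
\end{enumerate}
\end{enumerate}
The assumptions of~\cite{CO} imply \ref{H1}--\ref{H2}. If $k=2$, or if (b) holds, there is no condition on the homotopy groups of~$\NN$.

The limit problem can be described as follows. Suppose that an $\NN$-valued extension of~$v$ is continuous away from an $n$-dimensional surface~$K$. On a small $(k-1)$-sphere linking $K$ at~$\xi$, it has a free homotopy class $\sigma(\xi)$. Its mass is $\int_K|\sigma|_*\,d\HH^n$, where $|\cdot|_*$ is defined in~\eqref{norm}. We denote by $\PP$ the infimum of the mass over all singular extensions of~$v$. Their singular sets, together with the limits of sequences of bounded mass, form a class $\CC$ of objects that we call \emph{homotopy chains}. Each $S\in\CC$ has a mass measure~$\|S\|$, and $\M(S):=\|S\|(\oO)$. Precise definitions are in Section~\ref{sect:setting}.

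\begin{mainthm}\label{th:min}
Assume \ref{H1}--\ref{H2}, and let $u_\eps$ minimise $E_\eps$ in $W^{1,k}_v(\Omega,\R^m)$. Then
\[
 \lim_{\eps\to0}\frac{E_\eps(u_\eps)}{\Le}=\PP\in[0,+\infty].
\]
Suppose that $\PP$ is finite, as is always the case for $k=2$. Then every weak$^*$ limit point of $\Le^{-1}e_\eps(u_\eps)\,dx\mres\Omega$ has the form
\[
 \mu_{\min}=\|S_{\min}\|\mres\oO=\theta\,\HH^n\mres\Sigma,
\]
where $S_{\min}$ minimises the mass in $\CC$, the set $\Sigma\subseteq\oO$ is $n$-rectifiable, and $\theta$ takes values in the discrete set $\{|\sigma|_*\colon\sigma\in\pi_{k-1}(\NN)\}$. The varifold defined by $(\Sigma,\theta)$ is stationary in~$\Omega$.
\end{mainthm}

Theorem~\ref{th:min} is a consequence of the $\Gamma$-convergence result, Theorem~\ref{th:main} below. Condition~(a) is the exact condition on~$\NN$ under which all data can be allowed.

\begin{mainprop}\label{prop:sharp}
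Assume \ref{H1}. Let $n\geq1$, and suppose that $\pi_l(\NN)$ is infinite for some $1\leq l\leq k-2$. Then there exist $v\in W^{1-1/k,k}(\partial\Omega,\NN)$, $x_0\in\partial\Omega$ and $\kappa>0$ such that $v$ has a continuous extension $\oO\setminus\{x_0\}\to\NN$, and yet $\min_{W^{1,k}_v}E_\eps\geq\eps^{-\kappa}$ for all small~$\eps$.
\end{mainprop}

\begin{remark}
The chain $S_{\min}$ is a limit of singular sets of maps. We do not prove that it is the singular set of a single map. Nor do we address the convergence of the maps $u_\eps$ themselves, which is established in \cite{CFW1,CFW2} for $k=2$ and finite $\pi_1(\NN)$.
\end{remark}

Instead of adding homotopy classes, we record the class of a map on the boundary of almost every $k$-simplex. Restriction to generic skeleta is a classical device \cite{W1,HL}. The point here is that the resulting function obeys two triangle inequalities, which suffice for compactness and rectifiability. Recovery sequences are not built by inserting dipoles, as in~\cite{CO}. We restrict an approximating map to the $(k-1)$-skeleton of a cell complex and extend it again. Rectifiability lets us choose the complex so that almost no mass is added.

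Section~\ref{sect:setting} contains the definitions and the statement of Theorem~\ref{th:main}. The upper and lower bounds are proved in Sections~\ref{sect:upper} and~\ref{sect:lower}, and Theorem~\ref{th:min} in Section~\ref{sect:min}. The appendices deal with rectifiability, with boundary data (including Proposition~\ref{prop:sharp}), and with lower bounds in dimension~$k$.

\section{Setting of the problem and statement of the \texorpdfstring{$\Gamma$}{Gamma}-convergence result}\label{sect:setting}

Let $\Pi$ be the nearest-point projection onto~$\NN$, and fix $\delta_0>0$ such that $\Pi$ is smooth on $\{\dist(\cdot,\NN)\leq2\delta_0\}$. A map is \emph{close to~$\NN$} on a set if its distance from $\NN$ is less than $\delta_0$ there. If $B$ is an open set or a polyhedron of dimension~$l$, we write $E_\eps(u,B):=\int_Be_\eps(u)\,d\HH^l$. The Lebesgue measure of $E$ is denoted by~$|E|$.

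\subsection{The space of charges}

Let $\GG$ be the countable set of free homotopy classes of maps $\Sph^{k-1}\to\NN$. These are the orbits of $\pi_{k-1}(\NN)$, written multiplicatively, under the action of $\pi_1(\NN)$. Let $E_{\min}(\sigma)$ be the minimum of $\frac1k\int_{\Sph^{k-1}}|\nabla\phi|^k$ over the maps $\phi$ freely homotopic to~$\sigma$. As in \cite{CO,MRV}, we set
\begin{equation}\label{norm}
 |\sigma|_*:=\inf\Big\{\sum_{i=1}^rE_{\min}(\sigma_i)\colon
 \sigma=\sigma_1\cdots\sigma_r\ \text{in }\pi_{k-1}(\NN)\Big\}.
\end{equation}
This function is subadditive, invariant under inversion, and depends only on the free class. The embedding $W^{1,k}(\Sph^{k-1})\subseteq C(\Sph^{k-1})$ is compact, so only finitely many free classes satisfy $E_{\min}\leq M$, for any~$M$. Hence the infimum in~\eqref{norm} is attained, the values of $|\cdot|_*$ form a locally finite set, and there is $e_0>0$ such that $|\sigma|_*\geq e_0$ for all non-trivial~$\sigma$.

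We use the following standard fact.
\begin{enumerate}[label=(T)]
\item\label{T} Consider a $k$-ball with $r+1$ holes. There is a continuous map from it to~$\NN$, with free classes $\sigma$ on the outer boundary and $\sigma_0,\ldots,\sigma_r$ around the holes, if and only if these classes have representatives with $\sigma=\sigma_0\cdots\sigma_r$.
\end{enumerate}

Sublevel sets of $|\cdot|_*$ may be infinite, so we compactify them. Enumerate the non-trivial elements of~$\GG$ as $\tau_1,\tau_2,\ldots$ Identify $\tau_i$ with $(|\tau_i|_*,e_0/i)\in\R^2$, and the trivial class with~$0$. Let $\overline\GG$ be the closure of~$\GG$ in~$\R^2$, with the distance $d_*$ of the maximum norm. Its elements are called \emph{charges}. The set $\overline\GG$ is countable, and $|\sigma|_*:=d_*(\sigma,0)$ extends~\eqref{norm} without taking new values. In the situation of~\ref{T},
\begin{equation}\label{triangle}
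 d_*(\sigma,\sigma_0)\leq\sum_{i=1}^r|\sigma_i|_*.
\end{equation}
Indeed, if the sum vanishes then $\sigma=\sigma_0$. Otherwise, the sum is at least $e_0$ and at least $\big||\sigma|_*-|\sigma_0|_*\big|$.

\subsection{Homotopy chains}

Let $O\subseteq\R^d$ be bounded and open. (We will also use what follows with $d+1$ and $n+1$ in place of $d$ and~$n$.) For a compact set~$P$, let $O[P]:=\{z\colon P+z\subseteq O\}$. The letter $F$ denotes an oriented, non-degenerate $k$-simplex.

Given $F=[a_0,\ldots,a_k]$ and $F'=[a_0',\ldots,a_k']$, triangulate $\partial F\times[0,1]$ in the standard way, without new vertices. Map it to $\R^d$, affinely on each simplex, by $(a_i,0)\mapsto a_i$ and $(a_i,1)\mapsto a_i'$. The non-degenerate images of the $k$-simplices are the \emph{lateral simplices} of $(F,F')$. Each of them has an edge $[a_i,a_i']$.

\begin{definition}
A \emph{homotopy chain} $S$ in~$O$ assigns to each $F$ a measurable function $z\mapsto S(F+z)\in\overline\GG$, defined a.e.\ on $O[F]$, consistently with translations of~$F$. We require that $|S(F+z)|_*$ be independent of the orientation of~$F$, and that the following hold for a.e.\ $z$ such that the convex hull of the simplices involved lies in~$O$.
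\begin{enumerate}[label=(C\textsubscript{\arabic*})]
\item\label{C1} If $F$ is the union of coherently oriented simplices $F_0,\ldots,F_r$ with disjoint relative interiors, then $d_*(S(F+z),S(F_0+z))\leq\sum_{i=1}^r|S(F_i+z)|_*$.
\item\label{C2} If $F_1,\ldots,F_r$ are the lateral simplices of $(F,F')$, then $d_*(S(F+z),S(F'+z))\leq\sum_{i=1}^r|S(F_i+z)|_*$.
\end{enumerate}
A measure $\mu$ on $O$ \emph{dominates}~$S$ if, for every $F$ and every Borel set $E\subseteq O[F]$,
\begin{equation}\label{dominate}
 \int_E|S(F+z)|_*\,dz\leq\mu^F(E):=\int_F\mu(E+x)\,d\HH^k(x).
\end{equation}
We say that $S$ has \emph{finite mass} if a finite measure dominates it. We write $S_j\to S$ if $S_j(F+\cdot)\to S(F+\cdot)$ in measure, for every~$F$.
\end{definition}

\begin{prop}\label{prop:rect}
Let $S$ be a homotopy chain of finite mass. There exist an $n$-rectifiable set $\Sigma\subseteq O$ and, for $\HH^n$-a.e.\ $\xi\in\Sigma$ and each orientation of the normal space at~$\xi$, a charge $\sigma(\xi)\neq0$, with the following properties. The norm $\theta(\xi):=|\sigma(\xi)|_*$ does not depend on the orientation, and:
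\begin{enumerate}[label=(\roman*)]
\item For every $F$ and a.e.\ $z\in O[F]$,
\begin{equation}\label{slice}
 |S(F+z)|_*\leq\sum_{\xi\in\Sigma\cap(F+z)}\theta(\xi).
\end{equation}
If the intersection is a single point~$\xi$, then $S(F+z)=\sigma(\xi)$, for the orientation induced by~$F$.
\item The measure $\|S\|:=\theta\,\HH^n\mres\Sigma$ is the smallest finite measure that dominates~$S$. Its restriction to an open set depends only on the restriction of $S$ to that set.
\end{enumerate}
\end{prop}

The proof is in Appendix~\ref{app:rect}. Let $J_F(\xi)\leq1$ be the Jacobian of the orthogonal projection $T_\xi\Sigma\to F^\perp$. The area formula, applied to $(\xi,x)\mapsto\xi-x$ on $\Sigma\times F$, gives
\begin{equation}\label{area}
 \int_E\ \sum_{\xi\in\Sigma\cap(F+z)}\theta(\xi)\,dz
 =\int J_F(\xi)\,\HH^k\big(F\cap(\xi-E)\big)\,d\|S\|(\xi).
\end{equation}

\subsection{The topological singular set}

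A Borel map $u\colon O\to\R^m$ is \emph{generically continuous} if, for every compact polyhedron $P$ of dimension at most $k-1$, its restriction to $P+z$ is continuous for a.e.\ $z\in O[P]$. Maps that are continuous outside a closed $\HH^{n+1}$-null set have this property. So do precise representatives of $W^{1,p}$ maps with $p>k-1$, and we always use these representatives.

For such a map, we define $\Q(u)(F+z)$ to be the free class of $\Pi\circ u$ on $\partial F+z$ if $u$ is close to~$\NN$ there, and $0$ otherwise. By~\eqref{triangle}, the inequalities \ref{C1} and \ref{C2} hold for a.e.\ $z$ such that $u$ is close to $\NN$ on the $(k-1)$-skeleton of the configuration. (Extend $\Pi\circ u$ radially inside each $k$-simplex, and view $\partial F\times[0,1]$ as a ball with a hole.) In particular, $\Q(w)$ is a homotopy chain if $w$ is $\NN$-valued.

\begin{definition}\label{def:control}
A sequence $(u_j)$ of generically continuous maps is \emph{controlled} by the measures $\mu_j$ if $\sup_j\mu_j(O)<+\infty$ and:
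\begin{enumerate}[label=(\roman*)]
\item for every $(k-1)$-simplex~$P$, $\max_{P+z}\dist(u_j,\NN)\to0$ in measure on $O[P]$;
\item for every $F$, we have $|\Q(u_j)(F+z)|_*\leq a_j(z)+b_j(z)$, where $0\leq a_j\,dz\leq\mu_j^F$ and $b_j\to0$ in measure.
\end{enumerate}
\end{definition}

\begin{remark}\label{rk:stable}
Suppose that $u_j-u_j'\to0$ in $W^{1,p}$, with $p>k-1$. By Fubini's theorem and Morrey's inequality, $\max_{P+z}|u_j-u_j'|\to0$ in measure. So if $(u_j)$ is controlled, then $(u_j')$ is controlled by the same measures, and $\Q(u_j)$, $\Q(u'_j)$ have the same limits.
\end{remark}

Let $(F^i)_{i\geq1}$ enumerate the simplices with rational vertices, and set
\[
 \DD(S,S'):=\sum_{i\geq1}2^{-i}\int_{O[F^i]}\min\big\{1,d_*(S(F^i+z),S'(F^i+z))\big\}\,dz.
\]
The next two results are proved in Section~\ref{sect:local}, independently of Section~\ref{sect:upper}.

\begin{prop}\label{prop:compact}
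Let $(u_j)$ be controlled by $(\mu_j)$. Along a subsequence, $\mu_j\rightharpoonup^*\mu$ in $O$ and $\Q(u_j)$ converges to a homotopy chain dominated by~$\mu$. Moreover, if $S$ has finite mass and $\DD(\Q(u_j),S)\to0$, then $\Q(u_j)\to S$.
\end{prop}

\begin{prop}\label{prop:control}
Let $O$ be connected and let $u_\eps\in W^{1,k}(O,\R^m)$ satisfy $E_\eps(u_\eps,O)\leq C\Le$ along a sequence $\eps\to0$. Suppose that $\dist(u_\eps,\NN)\to0$ in measure on some non-empty open set. Then $(u_\eps)$ is controlled by the measures $\Le^{-1}e_\eps(u_\eps)\,dx$.
\end{prop}

\subsection{The \texorpdfstring{$\Gamma$}{Gamma}-convergence result}

We measure the singularities of an $\NN$-valued Sobolev map, on an open set or polyhedron $B$ of dimension~$l$, by
\[
 \EE(w,B):=\limsup_{T\to+\infty}\frac1{k\log T}\int_B\min\{|\nabla w|,T\}^k\,d\HH^l.
\]
If $\EE(w,B)$ is finite, then $\{|\nabla w|>T\}$ has measure at most $CT^{-k}\log T$ for $T\geq2$. Hence $\nabla w\in L^p(B)$ for all $p<k$.

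Energy may concentrate on $\partial\Omega$, so we work in a larger domain. Let $\Omega_t$ be the set where the signed distance from $\partial\Omega$, negative in~$\Omega$, is less than~$t$. Put $A_t:=\Omega_t\setminus\oO$. For a small fixed $t_0>0$, put $D:=\Omega_{t_0}$ and $A:=A_{t_0}$. Assumption~\ref{H2} enters through the following lemma, proved in Appendix~\ref{app:data}.

\begin{lemma}\label{lemma:collar}
If $t_0$ is small enough, there is $w_0\in W^{1,1}(A,\NN)$, with trace $v$ on $\partial\Omega$, such that:
\begin{enumerate}[label=(E\textsubscript{\arabic*})]
\item\label{E1} $\EE(w_0,A)<+\infty$, and $\EE(w_0,A_t)\to0$ as $t\to0$.
\item\label{E2} Let $G$ be an $l$-face of $[0,1]^d$, and let $h$ range over the negative powers of~$2$. If $l=k-1$, then $w_0\in W^{1,k}(hG+z)$ for a.e.\ $z\in A[hG]$. If $k\leq l<d$, then
\[
 \int_{A[hG]}\EE(w_0,hG+z)\,dz=\mathrm{o}(h^{l-1})\qquad\text{as }h\to0.
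\]
\end{enumerate}
In case~(b), one can take $w_0$ constant along the normals to $\partial\Omega$.
\end{lemma}

We fix such a map. Maps defined on $\Omega$ are extended to $D$ by~$w_0$, and $\Q$ is computed in~$D$. For a finite-mass chain $S$ in~$D$, we set $\M(S):=\|S\|(\oO)$.

\begin{definition}
A \emph{singular extension} of $v$ is a generically continuous map $w\colon D\to\NN$ such that $w=w_0$ in~$A$ and $\Q(w)$ has finite mass. We let $\PP$ be the infimum of $\M(\Q(w))$ over all singular extensions, with $\inf\emptyset=+\infty$. We let $\CC$ be the set of limits of sequences $\Q(w_j)$, where the $w_j$ are singular extensions with $\sup_j\M(\Q(w_j))<+\infty$.
\end{definition}

Such a sequence $(w_j)$ is controlled by the measures $\|\Q(w_j)\|$, because these all agree on~$A$. Therefore the elements of $\CC$ are homotopy chains of finite mass. Theorem~\ref{th:min} shows that $\PP$ does not depend on the choice of~$w_0$.

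\begin{mainthm}\label{th:main}
Assume \ref{H1}--\ref{H2}.
\begin{enumerate}[label=(\roman*)]
\item \emph{Compactness and lower bound.} Let $u_\eps\in W^{1,k}_v(\Omega,\R^m)$ satisfy $E_\eps(u_\eps)\leq C\Le$ along a sequence $\eps\to0$. Then, along a subsequence, $\Q(u_\eps)$ converges to some $S\in\CC$, and $\Le^{-1}e_\eps(u_\eps)\,dx\mres\Omega$ converges weakly$^*$ to a measure $\mu\geq\|S\|\mres\oO$. In particular, for every open set $B\subseteq\R^d$,
\[
 \|S\|(B\cap\oO)\leq\liminf_{\eps\to0}\frac{E_\eps(u_\eps,B\cap\Omega)}{\Le}.
\]
\item \emph{Upper bound.} For every $S\in\CC$ there is a family $(u_\eps)_{\eps>0}$ in $W^{1,k}_v(\Omega,\R^m)$ such that $\Q(u_\eps)\to S$ and
\[
 \limsup_{\eps\to0}\frac{E_\eps(u_\eps)}{\Le}\leq\M(S).
\]
\end{enumerate}
\end{mainthm}

\subsection{A few examples}

\begin{example}
Assume (b), with $w_0$ constant along normals. Let $K\subseteq\oO$ be a finite, smoothly embedded $n$-complex, and let $w\colon\oO\setminus K\to\NN$ be continuous and equal to $v$ on $\partial\Omega\setminus K$. Almost every translate of a simplex meets the singular set of the extended map in finitely many points. By~\ref{T} and Proposition~\ref{prop:rect}, $w$ is a singular extension and $\M(\Q(w))=\int_K|\sigma|_*\,d\HH^n$, where $\sigma$ is the class of $w$ around~$K$. For $n=1$ and $k=2$, this is the weighted length of \cite{BVV,CFW2}.
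\end{example}

\begin{example}
Under the assumptions of~\cite{CO}, we have $\overline\GG=\GG=\pi_{k-1}(\NN)$. Suppose that $u$ is smooth and sufficiently near $\NN$ on $\partial F$, where $F\subseteq\Omega$. By Property~(P\textsubscript{0}) in~\cite{CO}, $\Q(u)(F)$ is the intersection index of $F$ with the flat chain $\mathbf S_y(u)$ used there. So $\Q$ retains the intersection indices of that chain, which still make sense without commutativity.
\end{example}

\begin{example}
The points of $\overline\GG\setminus\GG$ are needed for compactness. Let $k=2$, $n=0$, and let $\pi_1(\NN)$ be free on $a$, $b$. Consider maps with two vortices at fixed points, of based classes $a$ and $b^jab^{-j}$. Their mass does not depend on~$j$. However, a triangle around both vortices carries the classes $ab^jab^{-j}$, which are pairwise non-conjugate.
\end{example}

\section{Upper bounds}\label{sect:upper}

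We first reduce the upper bound to the construction of an $\NN$-valued map $w$ with $\EE(w,\Omega)$ close to $\M(S)$. Then we construct such a map on $\Omega_t$, and finally we move it into~$\Omega$.

\subsection{\texorpdfstring{$\eps$}{Epsilon}-regularisation}

\begin{lemma}\label{lemma:trunc}
Let $O$ be a bounded, Lipschitz open set, and let $w\in W^{1,1}(O,\NN)$ with $\EE(w,O)<+\infty$. There are maps $u_\eps\in W^{1,k}(O,\R^m)$ that converge to $w$ in $W^{1,p}$ for all $p<k$ and satisfy
\[
 \limsup_{\eps\to0}\frac{E_\eps(u_\eps,B)}{\Le}\leq\EE(w,B)\qquad\text{for every open }B\subseteq O.
\]
If $O$ is $\Omega$ or $A$, and $w=v$ on $\partial\Omega$, we can take $u_\eps=v$ on $\partial\Omega$.
\end{lemma}

\begin{proof}
We use Lipschitz truncation at a level chosen by averaging, as in~\cite{DMS}. If the trace is prescribed, let $U\in W^{1,k}\cap L^\infty$ have trace~$v$; otherwise, let $U:=0$. Put $\zeta:=w-U$ and $g:=|\nabla\zeta|$, extended by zero outside~$O$. Let $Mg$ be the maximal function of~$g$. For $T\geq2$ we have $\int\min\{g,T\}^k\leq C\log T$, and therefore $\int_{\{g>T\}}g\leq CT^{1-k}\log T$. The weak-type estimate $|\{Mg>\Lambda\}|\leq C\Lambda^{-1}\int_{\{g>\Lambda/2\}}g$ gives
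\[
 \int_0^T\Lambda^k\,|\{Mg>\Lambda\}|\,\frac{d\Lambda}{\Lambda}
 \leq C\int g\min\{2g,T\}^{k-1}\leq C\log T.
\]
Take $T=\Le/\eps$. There is $\Lambda\in(1/\eps,T)$ such that $Z:=\{Mg>\Lambda\}$ satisfies
\[
 \Lambda^k|Z|\leq \frac{C\log T}{\log\Le}=\mathrm{o}(\Le).
\]
Outside a null set, $|\zeta(x)-\zeta(y)|\leq C|x-y|(Mg(x)+Mg(y))$. If $\zeta=0$ on $\partial\Omega$, then also $|\zeta(x)|\leq C\dist(x,\partial\Omega)\,Mg(x)$. So $\zeta$ agrees a.e.\ in $O\setminus Z$ with a uniformly bounded, $C\Lambda$-Lipschitz map $\zeta_\eps$, which vanishes on $\partial\Omega$ if the trace is prescribed.

Let $u_\eps:=U+\zeta_\eps$. Its energy on $Z$ is at most $C+C\Lambda^k|Z|$. Almost everywhere outside $Z$ we have $u_\eps=w$ and $|\nabla w|\leq\Lambda+|\nabla U|$, hence
\[
 k\,e_\eps(u_\eps)=|\nabla w|^k\leq\min\{|\nabla w|,2\Lambda\}^k+2^k|\nabla U|^k.
\]
As $\log\Lambda/\Le\to1$, the energy bound follows. Convergence in $W^{1,p}$ follows from $\Lambda^p|Z|\to0$.
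\end{proof}

Apply Propositions~\ref{prop:control} and~\ref{prop:compact} to these maps, on each component of~$O$. By Remark~\ref{rk:stable}, $\Q(u_\eps)\to\Q(w)$. Thus $\Q(w)$ has finite mass and
\begin{equation}\label{mass-E}
 \|\Q(w)\|(B)\leq\EE(w,B)\qquad\text{for every open }B\subseteq O.
\end{equation}
Now take $O=D$, $B=\Omega_t$, let $t\to0$ and use~\ref{E1}. We find that every $w\in W^{1,1}_v(\Omega,\NN)$ with $\EE(w,\Omega)<+\infty$ is a singular extension, and
\begin{equation}\label{mass-E2}
 \M(\Q(w))\leq\EE(w,\Omega).
\end{equation}

\subsection{A deformation lemma with sharp constant}

The next lemma is modelled on the deformation theorem of Federer and Fleming~\cite{FF}. Grids adapted to tangent planes were used by Feuvrier~\cite{Fe} in a different problem. We need no bound on the shape of the cells that join the grids.

\begin{lemma}\label{lemma:deform}
Let $(u_j)$ be a controlled sequence in~$D$, with $u_j=w_0$ in~$A$ and $\Q(u_j)\to S$. For every small $t>0$ there is $\hat w\in W^{1,1}(D,\NN)$, equal to $w_0$ outside a compact subset of~$\Omega_t$, such that $\DD(\Q(\hat w),S)\leq3t$ and
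\[
 \EE(\hat w,\Omega_t)\leq(1+Ct)\,\M(S)+C\big(t+\|S\|(A_t)\big)+\EE(w_0,A_t),
\]
where $C$ depends only on~$d$.
\end{lemma}

\begin{proof}
Let $\Sigma$ and $\theta$ be given by Proposition~\ref{prop:rect}.

\step{1}{Choice of a cell complex}
Choose finitely many disjoint compact sets $K_i\subseteq\Sigma\cap\oO$, with $\|S\|(\oO\setminus\bigcup K_i)<t$, such that the tangent planes of $\Sigma$ on $K_i$ are within $t$ of a fixed $n$-plane~$P_i$. Fix $\rho<t/20$ such that the mutual distances of the $K_i$ exceed $10\rho$. For $h\ll\rho$ a power of~$2$, let $X$ consist of:
\begin{itemize}
\item for each~$i$, the points within $3\rho$ of $K_i$ of a cubic lattice of step~$h$ that has $P_i$ as a coordinate plane;
\item the points of $h\Z^d$ at distance at least $2\rho$ from $\bigcup K_i$.
\end{itemize}
Every ball of radius $\sqrt d\,h$ contains at least one and at most $C$ points of~$X$. Consider the Delaunay complex of~$X$, whose cells are the convex hulls of the sets $X\cap\partial B$, with $B$ an open ball disjoint from~$X$. It is a face-to-face tiling of $\R^d$ by convex polytopes of diameter at most $Ch$, and a ball of radius $h$ meets at most $C$ of them. Within $3\rho/2$ of~$K_i$, it is the cubic grid of the $i$-th lattice. At distance more than $4\rho$ from~$\Omega$, it is the grid of $h\Z^d$.

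Let $V$ be the union of the $d$-cells that meet $\overline{\Omega_{t/2}}$. For $z\in B_\rho$, we have $\Omega\subset\!\subset \operatorname{int}V+z\subset\!\subset\Omega_t$. The cells that touch $\partial V$ belong to the standard grid, and their translates by $z$ lie in~$A_t$.

The $d$-simplices of the barycentric subdivision have the form $[b_0,\ldots,b_d]$, where $b_i$ is the barycentre of an $i$-cell $G_i$ and $G_0\subseteq\cdots\subseteq G_d$. We call them \emph{flag simplices}. A $k$-cell $G\subseteq V$ is \emph{inner} if $G\not\subseteq\partial V$. Its dual cell $G^*$ is the union of the $n$-simplices $[b_k,\ldots,b_d]$ with $G_k=G$. Define
\[
 I(z):=\sum_{G\text{ inner}}\HH^n(G^*)\sum_{\xi\in\Sigma\cap(G+z)}\theta(\xi).
\]
By~\eqref{area}, the mean of $I$ over $B_\rho$ equals $\int\omega\,d\|S\|$, where
\[
 \omega(\xi):=\frac1{|B_\rho|}\sum_{G\text{ inner}}J_G(\xi)\,\HH^k(G\cap B_\rho(\xi))\,\HH^n(G^*).
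\]
We have $\omega=0$ outside $\Omega_t$. Also $\omega\leq C$, because there are at most $C(\rho/h)^d$ non-zero terms, each at most $Ch^d$. If $\xi\in K_i$, only cells of the $i$-th grid occur, and $\HH^n(G^*)=h^n$. Those parallel to a given coordinate $k$-plane $L$ contribute at most $(1+Ch/\rho)J_L(\xi)$, and $J_L(\xi)\leq Ct$ unless $L=P_i^\perp$. Hence, for small~$h$,
\begin{equation}\label{mean}
 \frac1{|B_\rho|}\int_{B_\rho}I\leq I_0:=(1+Ct)\,\M(S)+C\big(t+\|S\|(A_t)\big).
\end{equation}

\step{2}{Homogeneous extension}
For a flag simplex in~$V$, let $l:=k-1$ if $G_k$ is inner. Otherwise, let $l\geq k$ be the largest index with $G_l\subseteq\partial V$. In barycentric coordinates, set
\[
 \Psi\Big(\sum_{i=0}^d\lambda_ib_i\Big):=\frac1s\sum_{i=0}^l\lambda_ib_i,\qquad s:=\sum_{i=0}^l\lambda_i.
\]
Outside~$V$, let $\Psi$ be the identity. A barycentre is kept in this formula exactly when its cell has dimension less than $k$ or lies in $\partial V$. So the definitions agree on common faces, and $\Psi$ is continuous outside a polyhedron $Y$ of dimension at most~$n$. Put $\Psi_z(x):=\Psi(x-z)+z$.

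Take $j$ and $z\in B_\rho$ such that
\begin{equation}\label{good0}
 u_j\text{ is continuous and close to }\NN\text{ on the $(k-1)$-skeleton of }V+z.
\end{equation}
We discard a null set of~$z$, so that the restrictions of $w_0$ to the cells touching $\partial V+z$ are Sobolev maps with matching traces, of class $W^{1,k}$ on the $(k-1)$-cells by~\ref{E2}. By approximation and a cut-off, there is a continuous $\NN$-valued map $g$ on the skeleton, of class $W^{1,k}$ on each $(k-1)$-cell, with $|g-\Pi\circ u_j|<\delta_0$ and $g=w_0$ on $\partial V+z$. Extend $g$ by $w_0$ outside the interior of $V+z$, and let $w':=g\circ\Psi_z$. For an inner cell~$G$, let $\sigma_G$ be the class of $\Pi\circ u_j$, or equivalently of~$g$, on $\partial G+z$.

A flag simplex with $l\geq k$ lies in a standard cube. There, $|\nabla w'|\leq Cs^{-1}|\nabla w_0|\circ\Psi_z$. We integrate over the fibres of $(s,\Psi_z)$ and find that the integral of $\min\{|\nabla w'|,T\}^k$ over the translated simplex is at most
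\[
 Ch^{d-l}\int_0^1s^{l-k}\,ds\int_{G_l+z}\min\{|\nabla w_0|,T\}^k\,d\HH^l.
\]
Hence these simplices contribute to $\EE$ at most
\[
 R(z):=C\sum_{l=k}^{d-1}\ \sum_{G\subseteq\partial V,\ \dim G=l}h^{d-l}\,\EE(w_0,G+z).
\]
There are $\mathrm{O}(h^{1-d})$ cells in $\partial V$. By~\ref{E2},
\begin{equation}\label{layer}
 \int_{B_\rho}R(z)\,dz\to0\qquad\text{as }h\to0.
\end{equation}

\step{3}{Splitting of the charges}
We omit the translation by $z$ in this step. Let $G$ be inner and let $\beta=[b_k,\ldots,b_d]$ be a simplex of~$G^*$. The flag simplices that contain $\beta$ fill the convex polytope
\[
 U_\beta:=\{sa+(1-s)b\colon a\in\partial G,\ b\in\beta,\ 0\leq s\leq1\},
\]
on which $\Psi(sa+(1-s)b)=a$. Each flag simplex with $l=k-1$ belongs to exactly one~$U_\beta$. Use orthogonal coordinates $x=(x',x'')\in\R^n\times\R^k$ with $\beta\subseteq\{x''=0\}$. Then $x''=sa''$, and $a\mapsto a''/|a''|$ is a bi-Lipschitz homeomorphism $\partial G\to\Sph^{k-1}$. So $w'(x)=\phi(x''/|x''|)$ on $U_\beta$, where $\phi\in W^{1,k}(\Sph^{k-1},\NN)$ has class $\sigma_G$, for a suitable orientation.

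Take an optimal factorisation of $\sigma_G$ in~\eqref{norm}, and maps $\phi_i$ that attain $E_{\min}$ for the factors. By~\ref{T} and smoothing, there are points $y_i\in B_1^k$ and a map $\psi\colon\overline{B^k_1}\setminus\{y_i\}_i\to\NN$, continuous and locally of class $W^{1,k}$, such that $\psi=\phi$ on $\Sph^{k-1}$ and $\psi(y)=\phi_i((y-y_i)/|y-y_i|)$ near~$y_i$. In polar coordinates,
\begin{equation}\label{psi}
 \int_{B^k_1}\min\{|\nabla\psi|,T\}^k\leq k|\sigma_G|_*\log T+C_\psi\qquad\text{for }T\geq1.
\end{equation}
For small $\gamma>0$, let $\ell(x'):=\gamma\dist(x',\partial\beta)$, or $\ell:=\gamma$ if $n=0$. The set $\Delta_\beta:=\{x'\in\beta,\ |x''|<\ell(x')\}$ lies in $U_\beta$, since $U_\beta$ is convex and contains a ball around the barycentre of~$\beta$. Define
\[
 \hat w(x):=\psi(x''/\ell(x'))\ \text{ in each }\Delta_\beta,\qquad \hat w:=w'\ \text{ elsewhere}.
\]
In $\Delta_\beta$ we have $|\nabla\hat w|\leq(1+\gamma)\ell^{-1}|\nabla\psi|(x''/\ell)$ and $\ell\leq1$. Scaling and~\eqref{psi} give $\EE(\hat w,\Delta_\beta)\leq(1+\gamma)^k|\sigma_G|_*\HH^n(\beta)$. In $U_\beta\setminus\Delta_\beta$ we have $|x''|\geq c\,\ell(x')$. Since $\log\ell$ is locally integrable, $\nabla\hat w$ is in $L^k$ there, and this set does not contribute to~$\EE$.

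The traces of all pieces match. Thus, if $R(z)$ is finite, $\hat w\in W^{1,1}(D,\NN)$ and
\begin{equation}\label{what}
 \EE(\hat w,\Omega_t)\leq(1+\gamma)^k\sum_{G\text{ inner}}|\sigma_G|_*\,\HH^n(G^*)+R(z)+\EE(w_0,A_t).
\end{equation}

\step{4}{Comparison of the singular sets}
Fix~$F$. Let $\mathscr B_j(F)$ be the set of pairs $(y,z)\in D[F]\times B_\rho$ for which the following \emph{fails}: on $\partial F+y$, the maps $u_j$ and $u_j\circ\Psi_z$ are continuous and close to~$\NN$, and their projections onto $\NN$ are homotopic. We claim that
\begin{equation}\label{bad}
 \limsup_{j\to+\infty}|\mathscr B_j(F)|\leq C_Fh,
\end{equation}
with $C_F$ independent of~$h$.

Write $y=\eta+z$. For a.e.\ $\eta$, the set $\partial F+\eta$ misses~$Y$; fix such an~$\eta$. Triangulate $\partial F+\eta$ by at most $C_Fh^{1-k}$ simplices, each contained in a flag simplex. Let $\Psi'$ be affine on each of them and equal to $\Psi$ at the vertices. Since $\Psi$ is projective on each flag simplex, $\Psi$ and $\Psi'$ map each of these simplices onto the same convex set. So they are homotopic as maps into the polyhedron $\Psi'(\partial F+\eta)$.

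Now join the identity to $\Psi'$ by a simplexwise affine homotopy on the triangulated cylinder $(\partial F+\eta)\times[0,1]$. Its image lies in $V\cup(\partial F+\eta)$ and consists of at most $C_Fh^{1-k}$ simplices, of dimension at most $k$ and diameter at most $Ch$. By~\eqref{area}, the set of $z$ for which the translated image meets $\Sigma$ has measure at most $C_Fh$. Consider the remaining $z\in B_\rho\cap D[F+\eta]$. By~\eqref{slice}, $S$ vanishes on all the translated $k$-simplices. So, except for a set of $z$ whose measure tends to zero as $j\to+\infty$, the map $u_j$ is close to $\NN$ on the translated $(k-1)$-skeleton and $\Q(u_j)$ vanishes on these $k$-simplices. Then the induced map on the $(k-1)$-skeleton of the cylinder extends to the whole cylinder, and $(\eta+z,z)\notin\mathscr B_j(F)$. Integrating in $\eta$ over a bounded set, we obtain~\eqref{bad}.

Let
\[
 B_j(z):=\sum_i2^{-i}\big|\{y\colon(y,z)\in\mathscr B_j(F^i)\}\big|.
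\]
By~\eqref{bad}, $\limsup_j\int_{B_\rho}B_j\to0$ as $h\to0$. Replacing $\Pi\circ u_j$ by $g$ does not change homotopy classes. Moreover, the set of $y$ for which $\partial F^i+y$ meets some $\Delta_\beta$ has measure tending to zero with~$\gamma$. Therefore
\begin{equation}\label{distance}
 \limsup_{\gamma\to0}\DD(\Q(\hat w),\Q(u_j))\leq B_j(z).
\end{equation}

\step{5}{Conclusion}
By~\eqref{mean}, the inequality $I(z)\leq(1+t)I_0$ holds on a fraction at least $t/(1+t)$ of~$B_\rho$. For fixed~$h$, cut each inner cell into simplices and use \eqref{triangle}, \eqref{slice} and $\Q(u_j)\to S$. We see that \eqref{good0} and
\[
 \sum_{G\text{ inner}}|\sigma_G|_*\,\HH^n(G^*)\leq I(z)+t
\]
hold outside a set of $z$ whose measure tends to zero as $j\to+\infty$. By~\eqref{layer} and Step~4, if we take $h$ small and then $j$ large, there is $z$ for which all these conditions hold, together with $R(z)\leq t$, $B_j(z)\leq t$ and $\DD(\Q(u_j),S)\leq t$. Finally we take $\gamma$ small, and the lemma follows from \eqref{what} and~\eqref{distance}.
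\end{proof}

\subsection{Construction of a recovery sequence}

\begin{prop}\label{prop:approx}
Let $S$ be as in Lemma~\ref{lemma:deform}. There are maps $w_i\in W^{1,1}_v(\Omega,\NN)$ with $\EE(w_i,\Omega)\leq\M(S)+1/i$ and $\Q(w_i)\to S$. In particular, $S\in\CC$.
\end{prop}

\begin{proof}
Let $\hat w$ be given by Lemma~\ref{lemma:deform}. Near $\partial\Omega$, use normal coordinates $(x,s)\in\partial\Omega\times(-t_0,t_0)$. Let $\Phi_a$ be the flow of a smooth, compactly supported vector field that equals $\partial_s$ there. For $0\leq a\leq t$, define
\[
 H_a:=\hat w\circ\Phi_{2a}\ \text{ in }\Omega_{t-2a},\qquad
 H_a(x,s):=w_0\big(x,\,t-a+|s-t+a|\big)\ \text{ for }s\geq t-2a.
\]
The two definitions match at $s=t-2a$, and $H_0=\hat w$. The map $w:=H_t$ equals $w_0(x,|s|)$ for $s\geq-t$. So $w=w_0$ in~$A$, $w$ has trace~$v$, and
\[
 \EE(w,\Omega)\leq(1+Ct)\,\EE(\hat w,\Omega_t)+C\,\EE(w_0,A_t).
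\]
The right-hand side is at most $\M(S)+\mathrm{o}(1)$ as $t\to0$.

To compare $\Q(w)$ with $\Q(\hat w)$, put $H_a:=\hat w$ for $a<0$ and $H_a:=w$ for $a>t$. Regard $H$ as a Sobolev map on $O:=D\times(-t,2t)\subseteq\R^{d+1}$. A change of variables for each $a$ gives $\EE(H,O)\leq Ct$, with $C$ independent of~$t$. By~\eqref{mass-E}, $\Q(H)$ is dominated by a measure of mass at most $Ct$. Apply \ref{C2} to $F\times\{0\}$ and $F\times\{2t\}$, and integrate over the translations in $D[F]\times(-t,0)$:
\[
 t\int_{D[F]}d_*\big(\Q(\hat w)(F+y),\Q(w)(F+y)\big)\,dy\leq 2t\,\HH^{k-1}(\partial F)\cdot Ct.
\]
Thus $\DD(\Q(w),S)\to0$ as $t\to0$. Along a suitable sequence $t\to0$ we obtain the maps~$w_i$. By~\eqref{mass-E2} they are singular extensions of bounded mass, so $\Q(w_i)\to S$ by Proposition~\ref{prop:compact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}.(ii)]
By the definition of $\CC$, Proposition~\ref{prop:approx} applies to~$S$. For each $w_i$, Lemma~\ref{lemma:trunc} and Remark~\ref{rk:stable} give maps $u^i_\eps\in W^{1,k}_v(\Omega,\R^m)$ with $\Q(u^i_\eps)\to\Q(w_i)$ and $\limsup_{\eps\to0}E_\eps(u^i_\eps)/\Le\leq\M(S)+1/i$. Let $u_\eps:=u_\eps^{i(\eps)}$, where $i(\eps)\to+\infty$ slowly enough. Then the energy bound holds and $\DD(\Q(u_\eps),S)\to0$. By Lemma~\ref{lemma:bdcontrol} below and Proposition~\ref{prop:compact}, $\Q(u_\eps)\to S$.
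\end{proof}

\section{Compactness and lower bounds}\label{sect:lower}

\subsection{Local results}\label{sect:local}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
Write $S_j:=\Q(u_j)$. Fix $F$, a compact set $K\subseteq O[F]$ and $M>0$. Let the vertices of $F'$ be within $\eta$ of those of~$F$, with $\eta$ small. The lateral simplices of $(F,F')$ have total area at most $C_F\eta$. Inequality~\ref{C2} holds for $S_j$ outside a set of $z$ whose measure tends to zero. Hence Definition~\ref{def:control}.(ii) gives
\begin{equation}\label{equi}
 \limsup_{j\to+\infty}\int_K\min\big\{M,d_*(S_j(F+z),S_j(F'+z))\big\}\,dz\leq C_F\,\eta\,\sup_j\mu_j(O).
\end{equation}
Let $g_j(z)\in\R^2$ be $S_j(F+z)$, with both coordinates truncated at~$M$. Apply~\eqref{equi} with $F'=F+e$, and average over $e$ against a mollifier $\varphi_\eta$. By Fatou's lemma, $\limsup_j\|g_j-g_j*\varphi_\eta\|_{L^1(K)}\leq C\eta$. For fixed~$\eta$, the sequence $g_j*\varphi_\eta$ is precompact in $L^1(K)$, so $(g_j)$ is precompact too. Moreover, $\limsup_j|\{z\colon|S_j(F+z)|_*>M\}|\leq C_F/M$ by Chebyshev's inequality. So $S_j(F+\cdot)$ is precompact for convergence in measure.

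Extract a subsequence along which $\mu_j\rightharpoonup^*\mu$ and $S_j(F^i+\cdot)$ converges for all~$i$. By~\eqref{equi}, $S_j(F+\cdot)$ is then Cauchy in measure for every~$F$. The defining properties of a homotopy chain pass to the limit. Fatou's lemma and $\mu_j^F\rightharpoonup^*\mu^F$ in $O[F]$ give~\eqref{dominate}.

Finally, a finite-mass chain satisfies the analogue of~\eqref{equi}, so it is determined by its values on the simplices~$F^i$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:control}]
For any polyhedron~$P$, Fubini's theorem gives
\begin{equation}\label{fubini}
 \int_{O[P]}E_\eps(u_\eps,P+z)\,dz\leq C_P\Le.
\end{equation}
Let $P$ be a $(k-1)$-simplex, $z_0\in O[P]$ and $\delta>0$. Choose a connected finite union $P'\supseteq P$ of $(k-1)$-simplices such that $P'+z_0$ lies in $O$ and has a simplex in the open set where $\dist(u_\eps,\NN)\to0$ in measure. Consider $z$ near~$z_0$, outside a set whose measure tends to zero. Then $\dist(u_\eps,\NN)$ is continuous on $P'+z$ and less than $\delta$ somewhere. By~\eqref{fubini} and Lemma~\ref{lemma:close}, it never equals~$\delta$. So it is less than $\delta$ on all of $P'+z$, which proves Definition~\ref{def:control}.(i).

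If $\mu_\eps$ is the rescaled energy measure, the density of $\mu_\eps^F$ is $a_\eps(z):=E_\eps(u_\eps,F+z)/\Le$. By~\eqref{fubini}, the assumptions of Lemma~\ref{lemma:lower} hold on $F+z$ for all $z$ outside a set of measure $C_F/M+\mathrm{o}(1)$. As $M$ is arbitrary, $(|\Q(u_\eps)(F+\cdot)|_*-a_\eps)^+\to0$ in measure.
\end{proof}

\subsection{The boundary value problem}

Let $v_\eps\in W^{1,k}(A,\R^m)$, with trace $v$ on $\partial\Omega$, be obtained by applying Lemma~\ref{lemma:trunc} to~$w_0$. Set $\nu_\eps:=\Le^{-1}e_\eps(v_\eps)\,dx\mres A$.

\begin{lemma}\label{lemma:bdcontrol}
Let $(u_\eps)$ be as in Theorem~\ref{th:main}.(i), extended by~$w_0$, and let $\mu_\eps:=\Le^{-1}e_\eps(u_\eps)\,dx\mres\Omega$. Then $(u_\eps)$ is controlled in $D$ by $\mu_\eps+\nu_\eps$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:control} to the maps $u_\eps$ extended by~$v_\eps$. Since $v_\eps\to w_0$ in $W^{1,p}(A)$ for all $p<k$, Remark~\ref{rk:stable} gives the result.
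\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}.(i)]
By Lemma~\ref{lemma:bdcontrol} and Propositions~\ref{prop:compact} and~\ref{prop:rect}, along a subsequence we have $\mu_\eps\rightharpoonup^*\mu$, $\nu_\eps\rightharpoonup^*\nu$ and $\Q(u_\eps)\to S$, with $\|S\|\leq\mu+\nu$. For every $t>0$, $\nu(\Omega_t)\leq\EE(w_0,A_t)$. So $\nu(\oO)=0$ by~\ref{E1}, and $\|S\|\mres\oO\leq\mu$. Proposition~\ref{prop:approx} shows that $S\in\CC$.
\end{proof}

\section{Proof of Theorem~\ref{th:min}}\label{sect:min}

Minimisers exist by the direct method. The class $\CC$ contains $\Q(w)$ for every singular extension~$w$. Together with Proposition~\ref{prop:approx} and~\eqref{mass-E2}, this gives $\inf_{\CC}\M=\PP$. Theorem~\ref{th:main} then implies $E_\eps(u_\eps)/\Le\to\PP$. For the finiteness of $\PP$ when $k=2$, see Remark~\ref{rk:finite}.

Suppose that $\PP$ is finite, and let $\mu_{\min}$ be a limit point of the rescaled energy measures. Theorem~\ref{th:main}.(i) gives $S_{\min}\in\CC$ with $\|S_{\min}\|\mres\oO\leq\mu_{\min}$. Since $\mu_{\min}(\R^d)=\PP\leq\M(S_{\min})$, the two measures coincide and $S_{\min}$ minimises the mass. The form of $\mu_{\min}$ follows from Proposition~\ref{prop:rect}.

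For stationarity we follow Ambrosio and Soner~\cite{AS}. By inner variations, which do not require $f$ to be differentiable, the symmetric tensor
\[
 T_\eps:=e_\eps(u_\eps)\,\mathrm{Id}-|\nabla u_\eps|^{k-2}(\nabla u_\eps)^{\mathsf T}\nabla u_\eps
\]
is divergence-free in~$\Omega$. It satisfies $|T_\eps|\leq Ce_\eps$, $T_\eps\leq e_\eps\mathrm{Id}$ and $\operatorname{tr}T_\eps\geq ne_\eps$. So a subsequence of $T_\eps/\Le$ converges to a measure $B\mu_{\min}$ that is divergence-free in~$\Omega$, with $B$ symmetric, $B\leq\mathrm{Id}$ and $\operatorname{tr}B\geq n$. Blowing up at $\mu_{\min}$-a.e.\ $\xi\in\Omega$, we find that $B(\xi)\,\HH^n\mres T_\xi\Sigma$ is divergence-free. Hence $B(\xi)$ vanishes on the normal space. The two inequalities then force $B(\xi)$ to be the orthogonal projection onto $T_\xi\Sigma$, and the varifold is stationary. \qed

\appendix

\section{Rectifiability: Proof of Proposition~\ref{prop:rect}}\label{app:rect}

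We use the slicing approach to rectifiability \cite{W2,AK}. The idea that slices vary in a $BV$ manner is due to Jerrard and Soner, and Step~3 adapts the maximal function argument of~\cite[Section~7]{AK}.

Let $\mu$ be a finite measure that dominates~$S$. In Steps~1--3 we fix an oriented linear $k$-plane~$L$ and write $z=(x,y)\in L^\perp\times L$. We consider positively oriented simplices $F\subseteq L$, and write $S_x(F+y)$ for $S(F+z)$. Fix such a simplex $F_1$, of diameter~$1$ and with $0$ in its interior, and let $F_r:=rF_1$ for rational $r>0$. Null sets of $x$ are discarded as needed.

\step{1}{The slices are finite sets}
Disintegrate $\mu=\int\delta_x\otimes\mu_x\,dx+\mu^s$, where the projection of $\mu^s$ onto $L^\perp$ is singular. The absolutely continuous part of $\mu^F$ has density $\mu_x(F+y)$. So \eqref{dominate} gives
\begin{equation}\label{A1}
 |S_x(F+y)|_*\leq\mu_x(F+y)\qquad\text{for a.e. }(x,y)\in O[F].
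\end{equation}
The set $Z_x:=\{p\colon\mu_x(\{p\})\geq e_0\}$ is finite. If $F+y$ misses $Z_x$, then all simplices of a fine enough iterated barycentric subdivision have $\mu_x$-measure less than~$e_0$. By~\eqref{A1} their charges vanish. By~\ref{C1}, $S_x(F+y)=0$ for a.e.\ such $(x,y)$.

\step{2}{The charge of a point}
Given $F$ and~$F'$, for a.e.\ $(x,y,y')$ we have
\begin{equation}\label{A2}
 S_x(F+y)=S_x(F'+y')\quad\text{if }F'+y'\subseteq F+y\text{ and }Z_x\cap(F+y)\subseteq\operatorname{int}(F'+y').
\end{equation}
Indeed, for fixed $y'-y$ we cut the region between the two simplices into simplices, and apply \ref{C1} and Step~1. Then we use Fubini's theorem.

Let $p\in Z_x$, and say that $F+y$ \emph{isolates} $p$ if $p$ is interior to $F+y$ and is the only point of $Z_x$ in it. In that case, for small~$r$, every translate of $F_r$ that contains $p$ lies in $F+y$. By~\eqref{A2}, for small~$r$, almost all translates of $F_r$ that contain $p$ have the same charge $\sigma_L(x,p)$, independent of~$r$. By~\eqref{A2} again, for any $F$ we have $S_x(F+y)=\sigma_L(x,p)$ for a.e.\ $(x,y)$ such that $F+y$ isolates~$p$. By~\eqref{A1}, $|\sigma_L(x,p)|_*\leq\mu_x(\{p\})$.

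Remove from $Z_x$ the points where $\sigma_L=0$, and let $\Sigma_L:=\{(x,p)\colon p\in Z_x\}$. Subdividing and using~\ref{C1}, we see that statement~(i) holds for all $F\subseteq L$, with $(\Sigma_L,\sigma_L)$ in place of $(\Sigma,\sigma)$. Recall that $\overline\GG\subseteq\R^2$, and define the $\R^2$-valued measure
\begin{equation}\label{A3}
 \nu_L:=\int\sum_{p\in Z_x}\sigma_L(x,p)\,\delta_{(x,p)}\,dx
 =\lim_{r\to0}\frac{S(F_r+z)}{\HH^k(F_r)}\,dz.
\end{equation}
The limit is weak$^*$ in~$O$. It holds on a.e.\ slice, and then by dominated convergence thanks to~\eqref{A1}. Thus $\nu_L$ is determined locally by~$S$, and depends neither on $\mu$ nor on~$F_1$. Its total variation, for the maximum norm, satisfies $|\nu_L|\leq\mu$.

\step{3}{$\Sigma_L$ is rectifiable}
We may assume $n\geq1$. Let $B\times B'\subset\!\subset O$ be a product of balls, and let $r<r_0$, with $r_0$ small. Let $\lambda$ be the projection of $\mu$ onto~$L^\perp$. For small $e\in L^\perp$, the lateral simplices of $(F_r,F_r+e)$ tile $\partial F_r+[0,1]e$. By \ref{C2} and~\eqref{dominate}, for Borel sets $E\subseteq B$,
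\[
 \int_E\int_{B'}d_*\big(S_{x+e}(F_r+y),S_x(F_r+y)\big)\,dy\,dx\leq Cr^{k-1}|e|\int_0^1\lambda(E+se)\,ds.
\]
So, if $|\chi|\leq1$, the function $x\mapsto\int_{B'}|S_x(F_r+y)|_*\,\chi(y)\,dy$ belongs to $BV(B)$, and the variation of its derivative is at most $Cr^{k-1}\lambda$. We apply the pointwise estimate for $BV$ functions in terms of the maximal function $M\lambda$, for all rational $r$ and a countable weakly$^*$ dense set of~$\chi$. For $x$, $x'$ outside a null set, we obtain
\begin{equation}\label{A4}
 \int_{B'}\Big||S_x(F_r+y)|_*-|S_{x'}(F_r+y)|_*\Big|\,dy\leq Cr^{k-1}|x-x'|\big(M\lambda(x)+M\lambda(x')\big).
\end{equation}
Let $E_i$ be the set of such $x$ for which $M\lambda(x)\leq i$ and distinct points of $Z_x$ are at distance at least $1/i$. These sets cover almost all of~$B$. Take $x,x'\in E_i$, $p\in Z_x\cap\frac12B'$ and $p'\in Z_{x'}$, with $|p-p'|<\min\{r_0,1/(2i)\}$. For $r<|p-p'|$, a translate of $F_r$ that contains $p$ contains no other point of $Z_x$ and no point of~$Z_{x'}$. So the left-hand side of~\eqref{A4} is at least $ce_0r^k$, and $r\leq Ci|x-x'|$. It follows that $|p-p'|\leq Ci|x-x'|$. Therefore $\Sigma_L$ is covered by countably many Lipschitz graphs over~$L^\perp$. By the area formula, $\nu_L=\sigma_LJ_L\,\HH^n\mres\Sigma_L$, and $J_L>0$ a.e.\ on~$\Sigma_L$.

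\step{4}{Independence of the direction}
Let $R$ be a rotation. The lateral simplices of $(F_r,RF_r)$ lie in $B_r(0)$ and have total area at most $Cr^k|R-\mathrm{Id}|$. From \ref{C2}, \eqref{dominate} and~\eqref{A3}, we deduce
\begin{equation}\label{A5}
 |\nu_L-\nu_{RL}|\leq C|R-\mathrm{Id}|\,\mu.
\end{equation}
Let $\mathscr L$ be a countable dense set of oriented $k$-planes, closed under reversal of the orientation. Set $\Sigma:=\bigcup_{L\in\mathscr L}\Sigma_L$, and extend each $\sigma_L$ by zero. By~\eqref{A5}, for $\HH^n$-a.e.\ $\xi\in\Sigma$ the map $L\mapsto\sigma_L(\xi)J_L(\xi)$ is Lipschitz on~$\mathscr L$. So $L\mapsto\sigma_L(\xi)$ extends to a continuous, $\overline\GG$-valued map on the set of oriented planes transverse to $T_\xi\Sigma$. This set has two connected components, one for each orientation of the normal space. Since $\overline\GG$ is countable, the map has a constant value $\sigma(\xi)$ on each component. The two values have the same norm $\theta(\xi)$, which is positive because $\xi$ belongs to some~$\Sigma_L$.

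We have $\theta J_L\,\HH^n\mres\Sigma=|\nu_L|\leq\mu$ for $L\in\mathscr L$, and $\sup_{L\in\mathscr L}J_L=1$. Hence
\[
 \theta\,\HH^n\mres\Sigma=\sup_{L\in\mathscr L}|\nu_L|\leq\mu,
\]
and this measure is determined locally by~$S$. By~\eqref{A5} and dominated convergence, $\nu_L=\sigma J_L\,\HH^n\mres\Sigma$ for \emph{every}~$L$. By the area formula and the uniqueness of disintegrations, $(\Sigma,\sigma)$ and $(\Sigma_L,\sigma_L)$ agree on a.e.\ plane parallel to~$L$. So (i) follows from Step~2. Finally, \eqref{slice} and~\eqref{area} show that $\theta\,\HH^n\mres\Sigma$ dominates~$S$, which completes the proof of~(ii). \qed

\section{Boundary data}\label{app:data}

\subsection{Proof of Lemma~\ref{lemma:collar}}

If $n=0$, then $v$ has an $\NN$-valued $W^{1,k}$ extension to a thin collar~\cite{BD}, and there is nothing more to prove. Let $n\geq1$. Suppose that $|\nabla w|\leq g/\chi$ on an $l$-dimensional set~$B$, where $g\geq1$, $g\in L^k(B)$ and $\chi\geq0$. Since $\min\{g/\chi,T\}^k\leq g^k\int_{\max\{\chi,1/T\}}^{\infty}kr^{-k-1}\,dr$, Fubini's theorem gives
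\begin{equation}\label{gauge}
 \EE(w,B)\leq\limsup_{r\to0}\ r^{-k}\int_{B\cap\{\chi<r\}}g^k\,d\HH^l.
\end{equation}

\medskip\noindent\emph{Case (b).}
In normal coordinates, let $w_0(x,s):=v(x)$, $\Sigma_0:=\Gamma\times[0,t_0]$ and $\chi:=\dist(\cdot,\Sigma_0)$. Then $w_0\in W^{1,1}$ and $|\nabla w_0|\leq C/\chi$. Push the Lebesgue measure forward by the Lipschitz parametrisations of~$\Sigma_0$. We obtain a finite measure $\lambda$ with $\lambda(\partial\Omega)=0$ and $\lambda(B_r(x))\geq cr^n$ for $x\in\Sigma_0$, $r\leq1$. By~\eqref{gauge},
\[
 \EE(w_0,B)\leq C\limsup_{r\to0}\ r^{-d}\int_B\lambda(B_{2r}(x))\,d\HH^l(x).
\]
For $B=A_t$, the right-hand side is at most $C\lambda(\overline{A_t})$, which gives~\ref{E1}. For $B=hG+z$, it is a multiple of the upper density at $z$ of the measure $E\mapsto\int_{hG}\lambda(E+x)\,d\HH^l(x)$. So its integral in $z$ is at most $Ch^l$. Finally, a.e.\ translate of a $(k-1)$-cube misses~$\Sigma_0$. This proves~\ref{E2}.

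\medskip\noindent\emph{Case $k=2$, and case (a).}
We claim that, after a change of the embedding of~$\NN$, there is an open set $\mathscr O\supseteq\NN$ in some $\R^M$ such that the pair $(\mathscr O,\NN)$ is $(k-1)$-connected and $v$ is the trace of a map $U\in W^{1,k}(A,\R^M)$ with values in a compact subset of~$\mathscr O$. The conclusions of the lemma do not depend on the embedding. If $k=2$, we take $\mathscr O=\R^m$ and any bounded extension~$U$.

For $k\geq3$ we use a theorem of Van Schaftingen \cite[Theorem~1.1$'$]{VS}, with exponent $k<d$:

\smallskip\noindent\emph{If $\NN'$ is a closed manifold with $\pi_1(\NN'),\ldots,\pi_{k-2}(\NN')$ finite and $\pi_{k-1}(\NN')$ trivial, then every map in $W^{1-1/k,k}(\partial\Omega,\NN')$ is the trace of a map in $W^{1,k}(\partial\Omega\times(0,1),\NN')$.}

\smallskip
By~(a), the universal cover of $\NN$ is compact, so $\pi_{k-1}(\NN)$ is finitely generated by Serre's theorem. Attaching finitely many $k$-cells to~$\NN$, we obtain a finite complex $\mathscr Y$ with $\pi_{k-1}(\mathscr Y)=0$ and the same lower homotopy groups. Realise $\mathscr Y$, up to homotopy equivalence, as a polyhedron in $\R^M$, and let $\NN'$ be the boundary of a smooth regular neighbourhood. By general position, the natural map $\NN'\to\mathscr Y$ is as highly connected as we wish, if $M$ is large. So $\NN\to\mathscr Y$ factors, up to homotopy, through a smooth embedding $\NN\to\NN'$. The pair $(\NN',\NN)$ is $(k-1)$-connected, and the theorem applies to~$\NN'$. The claim follows, with $\mathscr O$ a tubular neighbourhood of~$\NN'$.

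We now use the projection method of Hardt and Lin~\cite{HaL}. Cover a neighbourhood of $\NN\cup\overline{U(A)}$ by finitely many cubes of a fine grid, all contained in~$\mathscr O$. On the cubes that meet~$\NN$, let $\varrho$ be the nearest-point projection. Since $(\mathscr O,\NN)$ is $(k-1)$-connected, $\varrho$ extends to a Lipschitz, $\NN$-valued map on the $(k-1)$-skeleton of the other cubes. Extend it homogeneously to the remaining faces. Then $|\nabla\varrho|\leq C/\dist(\cdot,\mathscr X)$, where $\mathscr X$ is a finite union of affine planes of codimension~$k$. For small $y\in\R^M$, the restriction of $\varrho(\cdot-y)$ to $\NN$ is a diffeomorphism $\varphi_y$ of~$\NN$. As in~\cite{HaL}, for a.e.\ small $y$ the map $w_y:=\varphi_y^{-1}\circ\varrho\circ(U-y)$ belongs to $W^{1,1}(A,\NN)$, has trace~$v$, and satisfies
\[
 |\nabla w_y|\leq g/\chi_y,\qquad g:=C(1+|\nabla U|),\quad\chi_y:=\dist(U-y,\mathscr X).
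\]
Write the planes of $\mathscr X$ as $\{p_i=c_i\}$, with $p_i\colon\R^M\to\R^k$ orthogonal projections. The right-hand side of~\eqref{gauge} is at most a multiple of the sum of the upper densities of the measures $(p_i\circ U)_\#(g^k\HH^l\mres B)$ at the points $c_i+p_i(y)$. By Lebesgue's differentiation theorem,
\begin{equation}\label{avg}
 \int\EE(w_y,B)\,dy\leq C\int_Bg^k\,d\HH^l.
\end{equation}
Taking $B=A_t$ and using monotonicity in~$t$, we obtain \ref{E1} for a.e.~$y$. Taking $B=hG+z$, we obtain
\[
 \int\sum_hh^{1-l}\int_{A[hG]}\EE(w_y,hG+z)\,dz\,dy\leq C\sum_hh<+\infty,
\]
which gives the second part of~\ref{E2} for a.e.~$y$. On a.e.\ translate of a $(k-1)$-cube, $U$ is of class $W^{1,k}$, so the image of $p_i\circ U$ is a compact null subset of~$\R^k$. For a.e.~$y$, then, $\chi_y$ is bounded away from zero on this cube. Fubini's theorem gives the first part of~\ref{E2} for a.e.~$y$. We take for $w_0$ the map corresponding to any such~$y$. \qed

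\begin{remark}\label{rk:finite}
If $k=2$, the same construction works in $\Omega$ instead of~$A$. By \eqref{avg} and~\eqref{mass-E2}, it produces a singular extension of~$v$, so $\PP$ is finite.
\end{remark}

\subsection{Proof of Proposition~\ref{prop:sharp}}

We give a quantitative version of Bethuel's obstruction to the extension of traces~\cite{Be}. Let $l$ be the least index with $\pi_l(\NN)$ infinite, and fix $b\in\NN$. For every integer $q\geq1$ there is a $Cq$-Lipschitz map $\phi_q\colon\R^l\to\NN$, equal to $b$ outside $[-1,1]^l$, with the following property: every $W^{1,k}$ map $\zeta$ from an $l$-disk to~$\NN$, equal to $b$ on the boundary and in the class of~$\phi_q$, satisfies
\begin{equation}\label{degree}
 \int|\nabla\zeta|^l\geq cq^l.
\end{equation}
If $l=1$, take the projection of a minimising geodesic of the universal cover that joins two lifts of $b$ at distance comparable to~$q$. If $l\geq2$, the universal cover is compact. By the rational Hurewicz theorem, it carries a closed $l$-form with non-zero integral on some $l$-sphere, and we let $\phi_q$ consist of $q^l$ rescaled copies of that sphere.

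Flatten the boundary near a point~$x_0$, and use coordinates $(x',x'',s)\in\R^l\times\R^{d-l-1}\times[0,+\infty)$. Let $\Xi$ be a Lipschitz, $\R^l$-valued map that equals $x'$ on $[-2,2]^{d-1}\times\{0\}$ and $(2,\ldots,2)$ outside $[-3,3]^d$. Let $v_q$ be the trace of $\phi_q\circ\Xi$. The map $U_q:=b+(1-qs)^+(v_q-b)$ has trace $v_q$ and satisfies $\int|\nabla U_q|^k\leq Cq^{k-1}$.

Let $u$ have trace $v_q$, and let $\eps\leq1$. For a.e.\ $x''\in[-2,2]^{d-l-1}$, consider the box $P:=[-2,2]^l\times\{x''\}\times[0,2]$, whose dimension is at most $k-1$. By Lemma~\ref{lemma:close}, either $E_\eps(u,P)\geq c/\eps$ or $u$ is close to $\NN$ on~$P$. In the second case, \eqref{degree} applies to $\Pi\circ u$ on the disk $\{\max\{|x'|_\infty,s\}=a\}\cap P$, for a.e.\ $a\in(1,2)$. H\"older's inequality and integration in $a$ then give $E_\eps(u,P)\geq cq^k$. Integrating in~$x''$,
\begin{equation}\label{block}
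 E_\eps\big(u,[-2,2]^{d-1}\times[0,2]\big)\geq c\min\{q^k,1/\eps\}.
\end{equation}

Fix $\alpha$ with $n/k<\alpha<n/(k-1)$. Let $r_i:=c_02^{-i}$, with $c_0$ small, and $q_i:=\lceil r_i^{-\alpha}\rceil$. Place copies of $\phi_{q_i}\circ\Xi$, scaled by~$r_i$, in disjoint half-cubes that accumulate only at~$x_0$, and use the value $b$ elsewhere. This defines a continuous map $\oO\setminus\{x_0\}\to\NN$. Its boundary value $v$ belongs to $W^{1-1/k,k}$, because the rescaled maps $U_{q_i}$ have total $k$-energy at most $C\sum_ir_i^nq_i^{k-1}<+\infty$. Given a small~$\eps$, let $i$ be the largest index with $r_iq_i^{-k}\geq\eps$. By~\eqref{block} and scaling, every $u\in W^{1,k}_v(\Omega,\R^m)$ satisfies
\[
 E_\eps(u)\geq c\,r_i^nq_i^k\geq c\,\eps^{-(k\alpha-n)/(k\alpha+1)}.
\]
The proposition follows, with any positive $\kappa<(k\alpha-n)/(k\alpha+1)$. \qed

\section{Energy lower bounds when \texorpdfstring{$n=0$}{n=0}}

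\begin{lemma}\label{lemma:close}
Let $P$ be a convex polytope of dimension $l$, with $1\leq l\leq k-1$, and let $\delta>0$. There is $c>0$ with the following property. If $\eps\leq1$, $u\in W^{1,k}(P,\R^m)$ and $\dist(u(x),\NN)=\delta$ for some $x\in P$, then $E_\eps(u,P)\geq c/\eps$.
\end{lemma}

\begin{proof}
If the oscillation of $u$ on $P\cap B_\eps(x)$ is at least $\delta/2$, then Morrey's inequality gives $\int_P|\nabla u|^k\geq c\eps^{l-k}$. Otherwise $f(u)\geq c$ on this set, and the potential term is at least $c\eps^{l-k}$.
\end{proof}

The next lemma rests on the ball construction of Jerrard~\cite{Je} and Sandier~\cite{Sa}; see~\cite{MRV} for general targets when $k=2$. A preliminary averaging at scale $\eps$ removes the need for a non-degeneracy condition on~$f$.

\begin{lemma}\label{lemma:lower}
Let $F\subseteq\R^k$ be a $k$-simplex, and let $M,\eta>0$. The following holds for all small~$\eps$. Suppose that $u\in W^{1,k}(F,\R^m)$ has a trace of class $W^{1,k}$ that is close to~$\NN$, and that $E_\eps(u,F)+E_\eps(u,\partial F)\leq M\Le$. Then the class $\sigma$ of $\Pi\circ u$ on $\partial F$ satisfies
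\[
 |\sigma|_*\leq\frac{E_\eps(u,F)}{\Le}+\eta.
\]
\end{lemma}

\begin{proof}
Assume that $0$ is interior to~$F$, and let $r:=1/\Le$. Extend $u$ outside $F$ so that it is constant along rays from the origin. Then $E_\eps(u,(1+2r)F)\leq E_\eps(u,F)+CM$. On $F':=(1+r)F$, let $\bar u(x)$ be the average of $u$ over $B_\eps(x)$. By Jensen's inequality,
\begin{equation}\label{jensen}
 \frac1k\int_{F'}|\nabla\bar u|^k\leq E_\eps(u,F)+CM.
\end{equation}

Fix $\delta\in(0,\delta_0)$, and call $x\in F'$ \emph{bad} if $\delta\leq\dist(\bar u(x),\NN)\leq2\delta_0$. At a bad point, $E_\eps(u,B_\eps(x))\geq c_\delta>0$. Indeed, by Poincar\'e's inequality, either the gradient term is bounded from below, or $|u-\bar u(x)|<\delta/2$ on half of the ball, and then so is the potential term.

If $x\in F'$ and $\dist(x,F)>\eps$, then $E_\eps(u,B_\eps(x))\leq CM\eps\Le$, and $|\bar u(x)-u(x)|\leq C(M\eps\Le)^{1/k}$ by Morrey's inequality on~$\partial F$. So, for small~$\eps$, such a point is not bad and satisfies $\dist(\bar u(x),\NN)<\delta$. Moreover, $\Pi\circ\bar u$ has class $\sigma$ on~$\partial F'$. If there are no bad points, it follows that $\sigma$ is trivial.

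Otherwise, a maximal $2\eps$-separated set of bad points has at most $C_{\delta,M}\Le$ elements. We cover the bad points by the balls of radius $2\eps$ around these elements, and repeatedly merge two intersecting balls into one whose radius is the sum of their radii. We obtain disjoint closed balls, each containing a bad point, of total radius $r_0\leq C_{\delta,M}\,\eps\Le$. Their complement in $F'$ is connected, so $\dist(\bar u,\NN)<\delta$ on it. There, $w:=\Pi\circ\bar u$ satisfies $|\nabla w|^k\leq(1+C\delta)|\nabla\bar u|^k$.

Now dilate all the balls about their centres at the same rate, merging them when they touch, so that the total radius at time $s$ is $r_0e^s$. They remain in $F'$ as long as $r_0e^s\leq cr$, with $c=c(F)$. Let $\sigma_B$ be the class of $w$ on the boundary of a ball $B$, of radius~$r_B$. Between merging times, the energy of $w$ swept by the balls grows at the rate
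\[
 \sum_B\frac{r_B}k\int_{\partial B}|\nabla w|^k\geq\sum_BE_{\min}(\sigma_B)\geq|\sigma|_*,
\]
by scaling and~\ref{T}. Integrating in $s$ and using~\eqref{jensen}, we obtain
\[
 |\sigma|_*\log\frac{cr}{r_0}\leq(1+C\delta)\big(E_\eps(u,F)+CM\big).
\]
Since $\log(cr/r_0)\geq\Le-2\log\Le-C_{\delta,M}$, the lemma follows by taking first $\delta$ and then $\eps$ small.
\end{proof}

\end{document}
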